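\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\title{Dominating Higgs bundles by the Hitchin section in large rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\begin{abstract}
We determine the large rank limit of the harmonic maps in the Hitchin section. It is governed by an obstacle problem for the complex Monge--Amp\`ere operator on the cotangent bundle of the surface. The other Higgs bundles in the same fiber give subsolutions, so the Hitchin section dominates its fiber to leading order in the rank. We assume a condition on the limit of the spectral curves, which holds on a dense set and on an explicit ball of radius proportional to the rank. Tensor powers then give an exact result in every rank: a Fuchsian point maximizes, in its Hitchin fiber, every translation length for every invariant Finsler metric.
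\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a closed Riemann surface of genus $g\geq 2$, with fundamental group $\Gamma$ and hyperbolic metric $\sigma|dz|^2$. A reductive representation $\rho:\Gamma\to\SL(n,\C)$ has an equivariant harmonic map $f$ into the symmetric space, and so determines a Higgs bundle $(E,\phi)$. Write $\phi=A\,dz$. Up to a universal constant, $df(\xi\partial_z)$ is the Hermitian endomorphism $\xi A+\bar\xi A^*$. We denote by $|df(\xi)|_r$ the sum of its $r$ largest eigenvalues, and by $e(f)=\Tr(AA^*)/\sigma$ the energy density. The Higgs bundles with a given characteristic polynomial form a \emph{Hitchin fiber}. Each fiber contains one point of the Hitchin section, whose representation and harmonic map we denote by $\rho^0$ and $f^0$.

For $n=2$, Deroin and Tholozan \cite{DT} proved that $e(f)\leq e(f^0)$ throughout each fiber, and deduced that $\rho^0$ has larger translation lengths than $\rho$. They asked whether $\rho^0$ still maximizes translation lengths when $n\geq3$. Dai and Li conjectured the analogous statement for energy densities. They proved both, for the Riemannian translation length, when $\rho^0$ is Fuchsian, and treated a few other special families \cite{DL}. For $n\geq 3$, all these families have positive codimension in the Hitchin base.

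We study the question as $n\to\infty$. The natural size of $\phi$ is then $n$. A sequence of fibers, indexed by an infinite set of ranks $n$, is \emph{bounded} if the eigenvalues of $A$ have modulus at most $cn\sqrt\sigma$ for some constant $c$. Write the points of $T^*X$ as $\lambda\,dz$ and set
\[ U_n(z,\lambda)=\frac1n\log\bigl|\det(\lambda-A/n)\bigr|^2 . \]
This is a \emph{potential}: a function $V$, defined and plurisubharmonic in each such chart, for which $V-\log\sigma$ is globally defined. A bounded sequence \emph{converges} to the potential $U$ if $U_n\to U$ in $L^1_{loc}$. Every bounded sequence has a convergent subsequence.

For a potential $V$, let $\MA(V)$ be the determinant of the absolutely continuous part of its complex Hessian in $(z,\lambda)$. It is a function on $T^*X$, since $dz\wedge d\lambda$ does not depend on the chart. We call a limit $U$ \emph{tame} if
\[ \MA(U)=0 \quad\text{almost everywhere on}\quad \{U\geq\log(\sigma/4\ee^2)\}. \]
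There are two large classes of examples.
\begin{itemize}
\item If $c<1/(4\ee)$, every limit is tame. Indeed $U\leq2\log(|\lambda|+c\sqrt\sigma)$, and $U$ is pluriharmonic where $|\lambda|>c\sqrt\sigma$.
\item For any $c$, a limit is tame if $i\partial\bar\partial U$ is singular with respect to Lebesgue measure. Such limits are dense among all limits: each $U_n$ is one, as one sees by taking powers of the characteristic polynomial and rescaling.
\end{itemize}

Our main result is the following.

\begin{theo}\label{t:main}
Consider a sequence of Hitchin fibers with a tame limit. Let $f_n$ be the harmonic map of an arbitrary point of the fiber of rank $n$, and $f_n^0$ that of the Hitchin section. Then
\[ \int_X\bigl(e(f_n)-e(f_n^0)\bigr)_+=o(n^3),\qquad
\int_X\ \max_{r,\ \sigma|\xi|^2=1}\bigl(|df_n(\xi)|_r-|df_n^0(\xi)|_r\bigr)_+=o(n^2). \]
\end{theo}

The energy $\int_Xe(f_n^0)$ is at least $\pi(g-1)(n^3-n)/6$, by \eqref{eq:degree} below, so the first error term is of lower order. A compactness argument gives a uniform statement.

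\begin{coro}
Let $c<1/(4\ee)$ and $\eta>0$. For $n$ large enough, every polystable $\SL(n,\C)$-Higgs bundle on $X$ with eigenvalues bounded by $cn\sqrt\sigma$ satisfies $\int_X(e(f)-e(f^0))_+\leq\eta\int_Xe(f^0)$.
\end{coro}

These statements are asymptotic, and they compare harmonic maps. They do not settle the question of \cite{DT} in fixed rank, which we answer only for the fibers of Theorem \ref{t:fuchsian}.

\subsection{The Hitchin section in infinite rank}
Theorem \ref{t:main} comes from a description of the limit of $f_n^0$.

\begin{defi}
A \emph{subsolution} for $U$ is a potential $V\geq U$, equal to $U$ outside a compact set, such that $\MA(V)\geq4$ almost everywhere on $\{V>U\}$.
\end{defi}

Let $d\mathrm{vol}=d^2z\,d^2\lambda$ be Lebesgue measure on $T^*X$. For a locally bounded potential, let $\MM(V)=\frac18(i\partial\bar\partial V)^2$ be its Bedford--Taylor measure. It equals $\MA(V)\dvol$ when $V$ is smooth. Say that matrices $B_n$ of size $n$ have \emph{limit distribution} $\mu$ if $\frac1n\Tr P(B_n,B_n^*)\to\int P(\lambda,\bar\lambda)\,d\mu$ for every noncommutative polynomial $P$.

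\begin{theo}\label{t:limit}
Consider a sequence of Hitchin fibers with a tame limit $U$. There is a largest subsolution $W$ for $U$. It is locally bounded and satisfies
\[ \MM(W)=4\cdot\mathbf 1_{\{W>U\}}\dvol . \]
If $A_n^0\,dz$ is the Higgs field of the Hitchin section, then $A_n^0(z)/n$ has limit distribution $\frac1{4\pi}\Delta_\lambda W(z,\cdot)$, the convergence of the traces taking place in $L^1_{loc}$ with respect to $z$.
\end{theo}

The equation $\MA(W)=4$ is that of a hyperk\"ahler metric on $\{W>U\}$. For the nilpotent cone, this domain is the disc bundle $|\lambda|<\sqrt\sigma/4$. Hitchin \cite{H3} interpreted the metric on this disc bundle as a Higgs bundle for the group $\mathrm{SU}(\infty)$ of area preserving diffeomorphisms of the sphere. He proposed its deformations as an analogue of the Hitchin component for $\SL(\infty,\R)$, and Biquard \cite{Bi} constructed small deformations. Theorem \ref{t:limit} shows that weak solutions of this kind really are the limits of the finite rank solutions. We know of no earlier result of this type outside the Fuchsian locus.

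\subsection{Translation lengths in Fuchsian fibers}
For $h\in\SL(n,\C)$, let $\omega_r(h)$ be the logarithm of the spectral radius of $\Lambda^rh$. Applying Theorem \ref{t:limit} along a sequence of tensor powers removes all error terms.

\begin{theo}\label{t:fuchsian}
Let $j:\Gamma\to\SL(2,\R)$ be Fuchsian, let $n\geq2$, and let $\rho$ lie in the Hitchin fiber of $\rho^0=\Sym^{n-1}j$. Then $|df(\xi)|_r\leq|df^0(\xi)|_r$ at every point, and
\[ \omega_r(\rho(\gamma))\leq\omega_r(\rho^0(\gamma))\qquad\text{for all }\gamma\in\Gamma,\ 1\leq r<n. \]
Consequently $\rho^0$ maximizes, in its fiber, the translation lengths for every invariant Finsler metric on the symmetric space.
\end{theo}

Dai and Li \cite{DL} obtained the Riemannian case, together with the case of equality. Barman and Gupta \cite{BG} prove length domination for a different family of deformations of a Hitchin representation, those obtained by bending.

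\subsection{Strategy of the proof}
In \cite{DT}, Hitchin's equation is reduced to a scalar inequality on $X$, which is an equality for the Fuchsian solution. We use a scalar inequality on $T^*X$ instead. With $T=\lambda-A/n$, the unknown is $\frac1n\log\det(T^*T+\epsilon^2)$. This regularization is borrowed from the theory of the Brown measure \cite{Br,HS}. It exceeds $U_n$ appreciably on the pseudospectrum of $A/n$, in the sense of \cite{TE}. Hitchin's equation forces its Monge--Amp\`ere density to be at least $4$ there, in the limit.

The total Monge--Amp\`ere mass is topological. On the other hand, the bundle underlying the Hitchin section has a subbundle of degree about $n^2(g-1)/4$, and this bounds the integral of $\MA^{1/2}$ from below. The three constants match exactly, so the Hitchin section gives a solution. The comparison principle concludes.

Section \ref{s:prelim} collects the tools. Theorems \ref{t:main} and \ref{t:limit} are proved in Section \ref{s:proof}, and Theorem \ref{t:fuchsian} in Section \ref{s:fuchsian}.

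\section{Higgs bundles and potentials}\label{s:prelim}

\subsection{Hitchin's equation}
We refer to \cite{Co,H1,Si} for the correspondence between representations and Higgs bundles. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_p$ for the Schatten norms.

The curvature of a Hermitian holomorphic bundle over a disc is the endomorphism $\Theta$ such that $\partial_z\partial_{\bar z}|s|^2=|D_zs|^2-\langle\Theta s,s\rangle$ for holomorphic sections $s$. If $s_1,\dots,s_k$ is a holomorphic frame of a subbundle with orthogonal projection $\Pi$, then
\begin{equation}\label{eq:sub}
\partial_z\partial_{\bar z}\log|s_1\wedge\dots\wedge s_k|^2\geq-\Tr(\Pi\Theta).
\end{equation}
Hitchin's equation says that the harmonic metric has curvature $\Theta=A^*A-AA^*$. It is inherited by exterior and symmetric powers, on which $A$ acts as a derivation. Recall also that $\partial_z\partial_{\bar z}\log\sigma=\sigma/2$.

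\begin{lem}\label{l:bochner}
Let $S$ be a nonvanishing local holomorphic section of $\End E$ commuting with $A$. For any $\lambda\in\C$, with $T=\lambda-A$,
\begin{equation}\label{eq:commuting}
\partial_z\partial_{\bar z}\log\|S\|_2^2\geq\frac{\|T^*S+ST^*\|_2^2-4\|TS\|_2^2}{\|S\|_2^2}.
\end{equation}
Moreover $\int_X\sigma^{-1}\|\Theta\|_2^2\,d^2z\leq\frac12\int_X\|A\|_2^2\,d^2z$.
\end{lem}

\begin{proof}
Since $\mathrm{ad}A^*$ is the adjoint of $\mathrm{ad}A$, we have $-\langle[\Theta,S],S\rangle=\|[T^*,S]\|_2^2$. Also $\langle T^*S,ST^*\rangle=\|TS\|_2^2$. Thus \eqref{eq:commuting} is \eqref{eq:sub} in $\End E$. The same computation for the section $\phi$ of $\End E\otimes K_X$ gives $\partial_z\partial_{\bar z}(\|A\|_2^2/\sigma)\geq\|\Theta\|_2^2/\sigma-\|A\|_2^2/2$, which we integrate.
\end{proof}

\subsection{The Hitchin section}
Along the Hitchin section \cite{H2}, the bundle is $\bigoplus_{k=1}^nK_X^{(n+1-2k)/2}$. Let $F_k$ be the sum of the first $k$ factors and $\Pi_k$ the orthogonal projection on it. The degree of $F_k$ is $k(n-k)(g-1)$. The Higgs field maps $F_k$ to $F_{k+1}\otimes K_X$. The induced maps $F_k/F_{k-1}\to F_{k+1}/F_k\otimes K_X$ are isomorphisms that do not depend on the point of the section. Let $a_k$ be their norms in the coordinate $z$. Then
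\begin{equation}\label{eq:flux}
\Tr(\Pi_k\Theta)=a_k^2-\|\Pi_kA(1-\Pi_k)\|_2^2,
\end{equation}
and \eqref{eq:sub} gives
\begin{equation}\label{eq:degree}
\int_X a_k^2\,d^2z\geq\int_X\Tr(\Pi_k\Theta)\,d^2z\geq\pi k(n-k)(g-1).
\end{equation}
The next estimate is due to Li \cite{Li}. We include its short proof.

\begin{lem}\label{l:li}
We have $\prod_ka_k^2\geq((n-1)!)^2(\sigma/4)^{n-1}$.
\end{lem}

\begin{proof}
At the nilpotent point of the section, $a_k^2$ equals $b_k=k(n-k)\sigma/4$, which is also the curvature of $\det F_k$. Let $\ee^{u_k}$ be the ratio of our metric on $\det F_k$ to that one, with $u_0=u_n=0$. Then $a_k^2=b_k\ee^{u_{k-1}+u_{k+1}-2u_k}$ and $\partial_z\partial_{\bar z}u_k\geq b_k-a_k^2$. Suppose the maximum of $u_k(z)$ is positive, and take the smallest $k$ for which it is attained. At a maximum point $a_k^2<b_k$, a contradiction. Hence $\prod a_k^2/b_k=\ee^{-u_1-u_{n-1}}\geq1$.
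\end{proof}

\subsection{The Monge--Amp\`ere operator}
For a smooth function $u(z,\lambda)$, let $\LL_su$ be $\partial_z\partial_{\bar z}$ of its restriction to the complex line of slope $s$ through the point considered. If $u$ is plurisubharmonic, then $\MA(u)=u_{\lambda\bar\lambda}\inf_s\LL_su$.

We use three standard facts.
\begin{enumerate}
\item[(P1)] Bedford--Taylor products of locally bounded plurisubharmonic functions obey integration by parts, and are the weak limits of the products of their regularizations by convolution \cite{BT,GZ}. By Fatou's lemma, $\MM(V)\geq\MA(V)\dvol$. Likewise, if $u$ is a difference of locally bounded potentials, the measure $i\partial u\wedge\bar\partial u\wedge i\partial\bar\partial V$ can only decrease when $i\partial\bar\partial V$ is replaced by its absolutely continuous part.
\item[(P2)] If $V-\log(\sigma+|\lambda|^2)$ is bounded, then $\int\MM(V)=\pi^2(g-1)$. Indeed, on the ruled surface compactifying $T^*X$, the potential $V$ defines a bounded semipositive metric on the line bundle of the zero section. So $\int(\frac i{2\pi}\partial\bar\partial V)^2=2g-2$.
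\item[(P3)] If $\Delta u$ is a locally finite measure, its absolutely continuous part vanishes almost everywhere on $\{u=0\}$ \cite{APR}. Applying this after linear changes of coordinates, we see that the Hessians of two potentials have the same absolutely continuous part almost everywhere on the set where the potentials agree.
\end{enumerate}

\begin{lem}\label{l:usc}
Let $V_n\to V$ be potentials converging in $L^1_{loc}$. If functions $0\leq h_n\leq\MA(V_n)^{1/2}$ converge weakly in $L^2_{loc}$ to $h$, then $h\leq\MA(V)^{1/2}$ almost everywhere.
\end{lem}

\begin{proof}
For a nonnegative Hermitian $2\times2$ matrix $H$, we have $2\sqrt{\det H}=\inf\Tr(PH)$, where $P$ ranges over a countable dense set of positive matrices of determinant $1$. For each $P$, the inequality of measures $2h_n\dvol\leq\Tr(P\,\mathrm{Hess}\,V_n)$ passes to the limit. Take absolutely continuous parts, and then the infimum.
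\end{proof}

\begin{lem}\label{l:comparison}
Let $W$ be a locally bounded subsolution for $U$ with $\MM(W)\leq4\dvol$. Then every subsolution $V$ satisfies $V\leq W$.
\end{lem}

\begin{proof}
Let $V'=\max(V,W)$ and $u=V'-W$, which has compact support. By (P3), $\MA(V')\geq4$ almost everywhere on $\{u>0\}$. By (P1),
\[ 0\leq8\int u\,\bigl(\MM(V')-\MM(W)\bigr)=-\int i\partial u\wedge\bar\partial u\wedge i\partial\bar\partial(V'+W). \]
The absolutely continuous part of $i\partial\bar\partial V'$ is positive definite almost everywhere on $\{u>0\}$, so $du=0$ almost everywhere on this set. Since $u\in W^{1,2}$, the same holds on $\{u=0\}$. Hence $u=0$.
\end{proof}

\section{Proof of Theorems \ref{t:main} and \ref{t:limit}}\label{s:proof}

\subsection{An a priori bound}
We need a form of Simpson's estimate \cite{Si} that is linear in the rank.

\begin{lem}\label{l:apriori}
If the eigenvalues of $A$ have modulus at most $\varrho\sqrt\sigma$, then $\|A\|\leq(8\varrho+23n)\sqrt\sigma$.
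\end{lem}

\begin{proof}
Let $M=\max\|A\|/\sqrt\sigma$. On the tangent bundle, with points $t\partial_z$, put $r=|t|\sqrt\sigma$ and $\psi=\log\|\ee^{tA}\|^2$. Newton interpolation at the eigenvalues gives, for $r=1$,
\[ \|\ee^{tA}\|\leq\ee^\varrho\sum_{k<n}\frac{(2M)^k}{k!}\leq\ee^{\varrho}\,16^n\,\ee^{M/8}. \]
So $\psi\leq L:=2\varrho+2n\log16+M/4$ on $\{r=1\}$.

Let $S=\ee^{tA}$, and let $T=\lambda-A$ with $\lambda=\langle AS,S\rangle/\|S\|_2^2$. The second real derivative of $\log\|S\|_2^2$ in a unit direction $\tau$ of the $t$-plane is
\[ \partial_\tau^2\log\|S\|_2^2=\bigl(2\|TS\|_2^2+2\re\tau^2\langle T^2S,S\rangle\bigr)/\|S\|_2^2 . \]
Since $\langle TS,T^*S+ST^*\rangle=2\langle T^2S,S\rangle$, inequality \eqref{eq:commuting} gives, for all $s$ and $\tau$,
\[ (\LL_s+4\partial_\tau^2)\log\|S\|_2^2\geq\|T^*S+ST^*+2\tau^2TS\|_2^2/\|S\|_2^2\geq0 . \]
Apply this to $\Sym^kE$. The functions $\psi_k=\frac1k\log\|\Sym^k\ee^{tA}\|_2^2$ satisfy $(\LL_s+4\partial_\tau^2)\psi_k\geq0$. They converge uniformly to $\psi$, because the rank of $\Sym^kE$ is polynomial in $k$.

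Let $b=2r-r^2$. At a point with $0<r<1$, take $\tau$ radial, and $s$ such that $r$ is stationary along the line of slope $s$. Then $\LL_sr=r\sigma/4$, so $(\LL_s+4\partial_\tau^2)b\leq\sigma/8-8\sigma<0$. Thus $\psi_k-Lb$ has no maximum in $\{0<r<1\}$. In the limit, $\psi\leq Lb\leq2Lr$ on $\{r\leq1\}$.

Differentiating at $t=0$ shows that the numerical radius of $A$ is at most $L\sqrt\sigma$. Hence $M\leq2L=4\varrho+4n\log16+M/2$.
\end{proof}

\subsection{The potentials $W^\delta$}
Let $(E,\phi)$ have rank $n$, and let $\delta>0$. Set
\[ B=A/n,\qquad T=\lambda-B,\qquad C=T^*T-TT^*=\Theta/n^2,\qquad\epsilon=\delta\sqrt\sigma, \]
\[ G=(T^*T+\epsilon^2)^{-1},\qquad G'=(TT^*+\epsilon^2)^{-1},\qquad W^\delta=\frac1n\log\det(T^*T+\epsilon^2), \]
\[ Q=\epsilon^2\Tr(GG'),\qquad K=\epsilon^2\Tr(CGCG')=\epsilon^2\|G'^{1/2}CG^{1/2}\|_2^2 . \]
Note that $G'-G=G'CG$ and $TGT^*=1-\epsilon^2G'$. It follows that $\partial_{\bar\lambda}(GT^*)=\epsilon^2GG'$. We also have $nW^\delta_\lambda=\Tr(GT^*)$, and $GT^*=\lambda^{-1}+O(|\lambda|^{-2})$ at infinity. Therefore
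\begin{equation}\label{eq:fiber}
W^\delta_{\lambda\bar\lambda}=Q/n,\qquad\int_\C\epsilon^2GG'\,d^2\lambda=\pi\,\mathrm{Id},\qquad\int_\C W^\delta_{\lambda\bar\lambda}\,d^2\lambda=\pi .
\end{equation}

The next lemma is the key estimate.

\begin{lem}\label{l:key}
The function $W^\delta$ is a smooth potential, and $\MA(W^\delta)\geq KQ$. Moreover
\begin{equation}\label{eq:key}
2\bigl(1-\ee^{-n(W^\delta-U_n)}\bigr)\leq n\delta\,\partial_\delta W^\delta\leq\MA(W^\delta)^{1/2}+2n\delta\,\bigl(\sigma W^\delta_{\lambda\bar\lambda}\bigr)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Restrict to a line of slope $s$. Give $E\oplus E$ the metric $\epsilon^2h\oplus h$, where $h$ is the harmonic metric. Its curvature is $(\Theta-\sigma/2)\oplus\Theta$. The graph of $T$ is a holomorphic subbundle, and the projection on it has diagonal blocks $\epsilon^2G$ and $1-\epsilon^2G'$. The metric on its determinant is $\ee^{nW^\delta}$ times the flat metric of $\det E$. Since $\Tr\Theta=0$, inequality \eqref{eq:sub} gives
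\[ n\LL_sW^\delta\geq\epsilon^2\Tr\bigl(\Theta(G'-G)\bigr)=n^2K\geq0 . \]
With \eqref{eq:fiber}, this proves the first assertion.

Let $(v_i)$ and $(v'_i)$ be orthonormal eigenbases of $\epsilon^2G$ and $\epsilon^2G'$, with common eigenvalues $x_i\in(0,1]$. The matrix $O_{ij}=|\langle v_i,v'_j\rangle|^2$ is doubly stochastic. Since $C=G^{-1}-G'^{-1}$,
\[ Q=\epsilon^{-2}\sum O_{ij}x_ix_j,\qquad K=\epsilon^2\sum O_{ij}\frac{(x_i-x_j)^2}{x_ix_j}. \]
Two applications of the Cauchy--Schwarz inequality give
\[ \sqrt{KQ}\geq\sum O_{ij}|x_i-x_j|\geq\sum O_{ij}\bigl(x_i+x_j-2\sqrt{x_ix_j}\bigr)\geq2\sum x_i-2\epsilon\sqrt{nQ}. \]
Finally, $n\delta\,\partial_\delta W^\delta=2\sum x_i$, and $\sum x_i\geq1-\prod(1-x_i)=1-\ee^{-n(W^\delta-U_n)}$.
\end{proof}

\subsection{Every Higgs bundle gives a subsolution}
Fix a sequence of fibers converging to $U$, and a Higgs bundle in each. We add an index $n$ to the notation above when needed. By Lemmas \ref{l:apriori} and \ref{l:bochner}, there is a constant $M$ such that
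\begin{equation}\label{eq:bounds}
\|B_n\|\leq M\sqrt\sigma,\qquad\int_X\sigma^{-1}\|C_n\|_2^2\,d^2z=O(1/n).
\end{equation}
Let $V_n=W_n^\delta$ with $\delta=n^{-2}$. These potentials are locally uniformly bounded above, and $V_n\geq U_n$. After extraction, they converge to a potential $V$ in $L^1_{loc}$, almost everywhere, and in $L^1_{loc}$ of almost every fiber of $T^*X$. We may assume that $U_n\to U$ almost everywhere as well.

\begin{prop}\label{p:sub}
The potential $V$ is a subsolution for $U$. If $n^{-2}\leq\delta_n\to0$, then $W_n^{\delta_n}\to V$ in $L^1_{loc}$. For almost every $z$, the matrices $B_n(z)$ have a compactly supported limit distribution $\mu_z$, and $V(z,\lambda)=\int\log|\lambda-\zeta|^2\,d\mu_z(\zeta)$.
\end{prop}

\begin{proof}
Clearly $V\geq U$, with equality where $|\lambda|>M\sqrt\sigma$. Take $\delta=n^{-2}$ in \eqref{eq:key}. The left side tends to $2$ almost everywhere on $\{V>U\}$, and the last term tends to $0$ in $L^2$ by \eqref{eq:fiber}. So $\min(2,\MA(V_n)^{1/2})$ tends to $2$ locally in measure on $\{V>U\}$. By Lemma \ref{l:usc}, $V$ is a subsolution.

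Next, integrate the second inequality of \eqref{eq:key} in $\delta$. For $n^{-2}\leq\delta\leq1$, we get
\begin{equation}\label{eq:delta}
\bigl\|W_n^\delta(z,\cdot)-V_n(z,\cdot)\bigr\|_{L^2(\C)}\leq2\delta\sqrt{\pi\sigma}+\theta_n(z),\quad
\theta_n=\frac1n\int_{n^{-2}}^1\Bigl(\int_\C\MA(W_n^t)\,d^2\lambda\Bigr)^{1/2}\frac{dt}t .
\end{equation}
By (P2), $\int_X\theta_n^2\,d^2z=O(n^{-2}\log^2n)$. This proves the second assertion.

This bound and \eqref{eq:bounds} show that $\theta_n(z)\to0$ and $\frac1n\|C_n(z)\|_2^2\to0$ for almost every $z$. At such a point, consider a subsequential limit of the functionals $P\mapsto\frac1n\Tr P(B_n,B_n^*)$. It is positive and vanishes on the ideal generated by the commutator. By the spectral theorem, it is given by a probability measure $\mu$ on the disc of radius $M\sqrt\sigma$. For fixed $\delta$, approximating the logarithm by polynomials shows that, along this subsequence,
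\[ W_n^\delta(z,\lambda)\longrightarrow\int\log\bigl(|\lambda-\zeta|^2+\delta^2\sigma\bigr)\,d\mu(\zeta). \]
Letting $\delta\to0$ and using \eqref{eq:delta}, we find that $V(z,\cdot)$ is the logarithmic potential of $\mu$. This determines $\mu$, so the functionals converge.
\end{proof}

\subsection{The Hitchin section gives a solution}

\begin{prop}\label{p:solution}
Suppose that $U$ is tame and that the Higgs bundles lie in the Hitchin section. Then $V$ is locally bounded and $\MM(V)=4\cdot\mathbf 1_{\{V>U\}}\dvol$.
\end{prop}

The main step is the following lemma, which does not use tameness.

\begin{lem}\label{l:lower}
For the Hitchin section, $\int\MA(V)^{1/2}\dvol\geq\pi^2(g-1)/2$.
\end{lem}

\begin{proof}
Let $m=\lfloor n/2\rfloor$, $J=2\Pi_m-1$ and $\delta=n^{-1/10}$. Define a function on $T^*X$ by
\[ \nu=\re\,\epsilon^2\Tr(JCGG'). \]
By \eqref{eq:fiber} and \eqref{eq:degree}, and since $\Tr C=0$,
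\begin{equation}\label{eq:nu}
\int\nu\dvol=\pi\int_X\Tr(JC)\,d^2z\geq2\pi^2\,\frac{m(n-m)}{n^2}\,(g-1)\longrightarrow\frac{\pi^2(g-1)}2 .
\end{equation}

Outside the compact set $Z=\{|\lambda|\leq2M\sqrt\sigma\}$, we have $|\nu|\leq16\epsilon^2|\lambda|^{-4}\sqrt n\,\|C\|_2$. By \eqref{eq:bounds}, this region contributes $O(\delta^2)$ to the integral.

On $Z$, write $\Tr(JCGG')=\Tr(JG'CG)+\Tr([G',J]CG)$. For the first term, H\"older's inequality gives
\[ \epsilon^2\|G'CG\|_1\leq\epsilon^2\|G'^{1/2}\|_4\,\|G'^{1/2}CG^{1/2}\|_2\,\|G^{1/2}\|_4=\sqrt{K\,\epsilon^2\Tr G^2}. \]
Now $\epsilon^2\Tr G^2=Q+\frac{\epsilon^2}2\|G'CG\|_2^2\leq Q+\epsilon^{-4}K$, and $K\leq\epsilon^{-2}\|C\|_2^2$. For the second term, $[G',J]=-G'[TT^*,J]G'$. Altogether,
\begin{equation}\label{eq:nubound}
|\nu|\leq\sqrt{KQ}+\epsilon^{-4}\|C\|_2^2+2\epsilon^{-4}\|T\|\,\|[B,J]\|_2\,\|C\|_2 .
\end{equation}
By \eqref{eq:flux}, $\|[A,J]\|_2^2=8a_m^2-4\Tr(\Pi_m\Theta)$. Since $a_m\leq\|A\|$, inequality \eqref{eq:degree} gives $\int_X\|[B,J]\|_2^2\,d^2z=O(1)$. So the last two terms of \eqref{eq:nubound} have integral $O(\delta^{-4}n^{-1/2})$ over $Z$, which tends to $0$.

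By Lemma \ref{l:key} and \eqref{eq:nu}, we obtain $\liminf\int_Z\MA(W_n^\delta)^{1/2}\dvol\geq\pi^2(g-1)/2$. The integrands are bounded in $L^2$ by (P2), and $W_n^\delta\to V$ by Proposition \ref{p:sub}. We conclude by applying Lemma \ref{l:usc} to a weakly convergent subsequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:solution}]
Write $T$ in an orthonormal basis adapted to the flag $(F_k)$. Deleting the first row and the last column leaves a triangular matrix, whose determinant has modulus $\prod(a_k/n)$. Hence $\det(T^*T+\epsilon^2)\geq\epsilon^2\prod(a_k/n)^2$. Lemma \ref{l:li} and Stirling's formula give
\[ V\geq\log(\sigma/4\ee^2). \]
So $V$ is locally bounded, and (P2) applies to it. Moreover $\{V=U\}\subset\{U\geq\log(\sigma/4\ee^2)\}$. By tameness and (P3), $\MA(V)=0$ almost everywhere on $\{V=U\}$. On $\{V>U\}$ we have $\MA(V)\geq4$. In both cases $\MA(V)\geq2\MA(V)^{1/2}$. Therefore
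\[ \pi^2(g-1)=\int\MM(V)\geq\int\MA(V)\dvol\geq2\int\MA(V)^{1/2}\dvol\geq\pi^2(g-1). \]
Equality holds throughout. So $\MM(V)=\MA(V)\dvol$, and $\MA(V)=4$ almost everywhere on $\{V>U\}$.
\end{proof}

\subsection{End of the proof}
By Proposition \ref{p:solution} and Lemma \ref{l:comparison}, any limit $V$ arising from the Hitchin section is the largest subsolution $W$. In particular it does not depend on the subsequence. Proposition \ref{p:sub} and dominated convergence now give Theorem \ref{t:limit}. Let $\mu_z^0$ denote the limit distribution.

For Theorem \ref{t:main}, it is enough to show that every subsequence has a further subsequence along which the estimates hold. So we may assume that Proposition \ref{p:sub} applies both to $f_n^0$ and to $f_n$. Let $V$ and $\mu_z$ be the limits attached to $f_n$. Then $V\leq W$, and $W-V$ has compact support. For almost every $z$ and every smooth subharmonic function $\chi$ on $\C$,
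\[ \int\chi\,d\mu_z^0-\int\chi\,d\mu_z=\frac1{4\pi}\int(W-V)\,\Delta\chi\,d^2\lambda\geq0 . \]
By approximation, $\int\chi\,d\mu_z\leq\int\chi\,d\mu^0_z$ for all convex $\chi$. Taking $\chi=|\lambda|^2$ gives $\lim n^{-3}(e(f_n)-e(f_n^0))\leq0$ at $z$.

If $r_n/n\to t$ and $\xi_n\to\xi$, with $\sigma|\xi_n|^2=1$, then
\[ n^{-2}|df_n(\xi_n)|_{r_n}=\min_{|a|\leq2M}\Bigl(\frac{r_n}na+\frac1n\Tr(\xi_nB_n+\bar\xi_nB_n^*-a)_+\Bigr)\longrightarrow\min_{|a|\leq2M}\Bigl(ta+\int(2\re\xi\lambda-a)_+\,d\mu_z\Bigr), \]
and likewise for $f_n^0$. The last integrand is convex in $\lambda$. So the second integrand of Theorem \ref{t:main}, divided by $n^2$, tends to $0$ at $z$. Both estimates follow by dominated convergence. \qed

\section{Exact domination in Fuchsian fibers}\label{s:fuchsian}

Let $j$ be Fuchsian. Its Higgs field $A_j\,dz$ has eigenvalues $\pm\sqrt q$, for a quadratic differential $q\,dz^2$. Let $\mathcal E_z$ be the numerical range of $A_j(z)$. It is a filled ellipse centered at $0$, and these ellipses form a compact set $\mathcal E\subset T^*X$. Put $p_N(\lambda)=\prod_{i=0}^N\bigl(\lambda-(N-2i)\sqrt q\bigr)$. Theorem \ref{t:fuchsian} follows from the next statement.

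\begin{prop}\label{p:schwarz}
Let $(E,\phi)$ be a solution of Hitchin's equation, of any rank, with $p_N(A)=0$ for some $N\geq1$. Then the numerical range of $A(z)$ lies in $N\mathcal E_z$ for every $z$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{t:fuchsian}]
Let $N=r(n-r)$. The Higgs field of $\Lambda^rE$ is annihilated by $p_N$. If $q\not\equiv0$, this is because it is generically diagonalizable, with eigenvalues among the roots of $p_N$. If $q\equiv0$, it follows by putting $A$ in strictly triangular form. The proposition gives
\[ |df(\xi)|_r\leq N|df_j(\xi)|_1=|df^0(\xi)|_r, \]
where $f_j$ is the harmonic map of $j$.

The flat connection is $D+\phi+\phi^*$, with $D$ unitary. So $\omega_r(\rho(\gamma))\leq N\int|df_j(\dot\alpha)|_1$ for every loop $\alpha$ representing $\gamma$. Since $f_j$ is a diffeomorphism \cite{SY}, we can take for $\alpha$ the closed geodesic of the metric it induces. The right side is then $N\omega_1(j(\gamma))=\omega_r(\rho^0(\gamma))$.

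These inequalities say that the Jordan projection of $\rho(\gamma)$ lies in the convex hull of the Weyl orbit of that of $\rho^0(\gamma)$. This gives the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:schwarz}]
For $k\geq1$, let $n=kN+1$, and consider the fiber with characteristic polynomial $p_{kN}$. These fibers converge to $U=\frac12\int_{-1}^1\log|\lambda-t\sqrt q|^2dt$. This limit is pluriharmonic outside a closed null set, hence tame. The Hitchin section gives $\Sym^{n-1}j$, whose Higgs field has numerical range in $n\mathcal E$. So the largest subsolution $W$ equals $U$ outside $\mathcal E$.

The Higgs field $A_k$ of $\Sym^kE$ is annihilated by $p_{kN}$, again by considering the cases $q\not\equiv0$ and $q\equiv0$. Let $d$ be the rank of $\Sym^kE$, which is polynomial in $k$. Off the zero set of $p_{kN}(n\lambda)$, put
\[ T=\lambda-A_k/n,\qquad R=T^{-1},\qquad v=\log(\|R\|_2^2/d),\qquad V_n=U_n+\frac{v+\log\sigma}n . \]
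Since $p_{kN}(n\lambda)R$ is a polynomial in $\lambda$ and $A_k$ with holomorphic coefficients, $V_n$ extends to a potential. We have $\ee^v\geq\|T\|^{-2}$, and $V_n-U_n\to0$ locally uniformly outside a compact set. By the maximum principle in the fibers, the $V_n$ are locally uniformly bounded above. After extraction, they converge in $L^1_{loc}$ and almost everywhere to a potential $V\geq U$, equal to $U$ outside a compact set.

We check that $V$ is a subsolution. Let $Y=T^*R+RT^*$. By \eqref{eq:commuting},
\[ \LL_sv\geq n^2\,\frac{\|Y\|_2^2-4d}{\|R\|_2^2}. \]
On the other hand, $v_{\lambda\bar\lambda}=\|R^2+v_\lambda R\|_2^2/\|R\|_2^2$, and
\[ \langle R^2+v_\lambda R,Y\rangle=2\|R\|_2^2+2v_\lambda\Tr R^*,\qquad|\Tr R^*|\leq\sqrt d\,\|R\|_2 . \]
By the Cauchy--Schwarz inequality, $v_{\lambda\bar\lambda}^{1/2}\|Y\|_2/\|R\|_2\geq2-2|v_\lambda|\ee^{-v/2}$. Since $\MA(V_n)\geq n^{-2}\MA(v)$, we get
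\[ \MA(V_n)^{1/2}\geq2-2\ee^{-v/2}\bigl(|v_\lambda|+v_{\lambda\bar\lambda}^{1/2}\bigr). \]
The functions $v_\lambda$ and $v_{\lambda\bar\lambda}$ are $O(n)$ in $L^1_{loc}$, because $V_n$ and $U_n$ are plurisubharmonic and bounded in $L^1_{loc}$. The factor $\ee^{-v/2}$ decays exponentially in $n$ at almost every point of $\{V>U\}$. So the right side tends to $2$ locally in measure on this set, and Lemma \ref{l:usc} applies.

By Theorem \ref{t:limit}, $V\leq W$, so $V=U$ outside $\mathcal E$. There the $U_n$ are pluriharmonic and converge locally uniformly. Hartogs' lemma therefore gives $\|R\|\leq\ee^{o(n)}$, uniformly on compact sets disjoint from $\mathcal E$.

Fix $z$ and $t\in\C$, and apply Cauchy's formula on a contour $\kappa$ surrounding $\mathcal E_z$:
\[ \|\ee^{tA}\|^k=\|\ee^{tA_k}\|\leq\exp\Bigl(n\max_{\lambda\in\kappa}\re(t\lambda)+o(n)\Bigr). \]
Let $k\to\infty$, and then shrink $\kappa$. We obtain $\log\|\ee^{tA}\|\leq N\max_{\mathcal E_z}\re(t\lambda)$ for all $t$. Differentiating at $t=0$ along each ray proves the proposition.
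\end{proof}

\section{Perspectives}

Three points are left open.

First, we expect Theorem \ref{t:main} to hold without tameness. This hypothesis was used only to exclude regions where $V=U$ and $0<\MA(U)<4$. If such regions occur, Lemma \ref{l:lower} no longer forces equality.

Second, we have not studied the regularity of $W$ or of the boundary of $\{W>U\}$. In particular, we do not prove that our limits coincide with Biquard's smooth metrics near the Fuchsian one.

Third, Theorem \ref{t:limit} computes the limit of the metrics induced by $f_n^0$, but not that of the length spectrum of $\rho_n^0$. When $\{W>U\}$ is fiberwise convex and contains the rescaled spectral curves, it is natural to expect that $\omega_1(\rho_n^0(\gamma))/n$ converges to the length of $\gamma$ for the dual Finsler metric. A proof requires a lower bound on the holonomy, which our method does not provide.

\begin{thebibliography}{APR}

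\bibitem[APR]{APR} L. Ambrosio, A. Ponce, R. Rodiac, \emph{Critical weak-$L^p$ differentiability of singular integrals}, Rev. Mat. Iberoam. 36 (2020).

\bibitem[BG]{BG} P. Barman, S. Gupta, \emph{Entropy and domination for quasi-Hitchin representations}, arXiv:2608.27939.

\bibitem[BT]{BT} E. Bedford, B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).

\bibitem[Bi]{Bi} O. Biquard, \emph{M\'etriques hyperk\"ahl\'eriennes pli\'ees}, Bull. Soc. Math. France 147 (2019).

\bibitem[Br]{Br} L. G. Brown, \emph{Lidskii's theorem in the type II case}, in Geometric methods in operator algebras (Kyoto, 1983), Longman, 1986.

\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).

\bibitem[DL]{DL} S. Dai, Q. Li, \emph{Domination results in $n$-Fuchsian fibers in the moduli space of Higgs bundles}, arXiv:2005.13960.

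\bibitem[DT]{DT} B. Deroin, N. Tholozan, \emph{Dominating surface group representations by Fuchsian ones}, Int. Math. Res. Not. (2016).

\bibitem[GZ]{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.

\bibitem[HS]{HS} U. Haagerup, H. Schultz, \emph{Brown measures of unbounded operators affiliated with a finite von Neumann algebra}, Math. Scand. 100 (2007).

\bibitem[H1]{H1} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. 55 (1987).

\bibitem[H2]{H2} N. Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem[H3]{H3} N. Hitchin, \emph{Higgs bundles and diffeomorphism groups}, Surveys in Differential Geometry 21 (2016).

\bibitem[Li]{Li} Q. Li, \emph{Harmonic maps for Hitchin representations}, arXiv:1806.06884.

\bibitem[SY]{SY} R. Schoen, S.-T. Yau, \emph{On univalent harmonic maps between surfaces}, Invent. Math. 44 (1978).

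\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).

\bibitem[TE]{TE} L. N. Trefethen, M. Embree, \emph{Spectra and pseudospectra}, Princeton University Press, 2005.

\end{thebibliography}

\end{document}
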